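\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\setminus}{\smallsetminus}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Oc{{\mathcal O}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Xc{{\mathcal X}}
\newcommand\m{{\mathfrak m}}
\newcommand\disc{{\mathfrak d}}
\newcommand\ord{\operatorname{ord}}
\newcommand\mult{\operatorname{mult}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Topology and Lipschitz geometry]{Topology and Lipschitz geometry of
complex surfaces:\\ finiteness theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the embedded topological type of a reduced surface germ in
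$\C^3$, with isolated singularity or not, determines its ambient Lipschitz
geometry up to finitely many possibilities. The same statement fails for
hypersurfaces in $\C^n$ for every $n\ge4$. We also prove that the normal
surface singularities with a given local fundamental group, in any embedding
dimension, are isomorphic to algebraic germs of bounded degree. So they too
have only finitely many Lipschitz geometries.
\end{abstract}
\maketitle

\section{Introduction}

This paper answers one question in two settings. The question is whether a
single topological type of complex surface singularity can carry infinitely
many Lipschitz geometries. We show that it cannot, both for arbitrary reduced
surfaces in $\C^3$ and for normal surfaces of any embedding dimension.

We first fix the terms. Two germs $(X,0)$ and $(X',0)$ in $(\C^n,0)$ have the
same \emph{embedded topological type} if a germ of homeomorphism of $(\C^n,0)$
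takes one to the other, and the same \emph{ambient Lipschitz type} if this
homeomorphism can be chosen bilipschitz. Two germs, possibly in different
spaces, have the same \emph{outer Lipschitz type} if they are bilipschitz
homeomorphic for the restrictions of the euclidean distance. The outer type
does not depend on the embedding. It determines the \emph{inner} type, which is
defined using lengths of paths.

For plane curves the embedded topology determines the outer Lipschitz type
(Pham and Teissier \cite{PT}). For surfaces in $\C^3$ it does not even
determine the inner type (Birbrair, Fernandes and Neumann \cite{BFN}), so
finiteness is the most one can hope for. Mostowski \cite{Mo} proved that
algebraic germs of bounded degree have finitely many Lipschitz types. This
settles the question for isolated hypersurface singularities, where the Milnor
number bounds the order of determinacy. The difficulty lies in the cases where
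that argument is not available.

\subsection*{Surfaces in $\C^3$}
A non-isolated surface singularity is not finitely determined. Its analytic
type may depend on arbitrary functions, such as the cross-ratio of four sheets
along a curve, and it need not be isomorphic to an algebraic germ (Whitney
\cite{Wh}). Parusi\'nski and P\u aunescu \cite{PP} proved that generically
Zariski equisingular families of such surfaces are Lipschitz trivial; see
Neumann and Pichon \cite{NP} for the isolated case. Our first result assumes
only a homeomorphism.

\begin{theorem}\label{th:hypersurface}
The reduced surface germs in $(\C^3,0)$ with a given embedded topological type
have only finitely many ambient Lipschitz types.
\end{theorem}

The restriction on the dimension is needed.

\begin{theorem}\label{th:example}
Let $n\ge4$ and let $x,y,z,w$ be the first four coordinates of $\C^n$. The
hypersurface germs
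$$X_k=\{x^3z+w^kx^2y^2+y^5+z^{10}=0\}\subset(\C^n,0),\qquad k\ge1,$$
have the same embedded topological type and pairwise distinct outer Lipschitz
types.
\end{theorem}

\subsection*{Normal surfaces}
The closest earlier result is due to Belotto da Silva, Fantini, N\'emethi and
Pichon \cite{BFNP}. They proved that the link of a normal surface singularity
bounds its multiplicity, and leaves finitely many possibilities for the graph
which resolves the generic hyperplane sections and polar curves. These data are
closely tied to the inner geometry classified in \cite{BNP}, but they do not
record the distances between sheets on which the outer geometry depends. When
the inner and outer metrics are equivalent the topology determines the data
completely \cite{BFP}. In the other direction, Cherik \cite{Ch} constructed
infinitely many outer Lipschitz types of non-normal isolated surface
singularities with any prescribed normalization.

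The \emph{local fundamental group} of a normal surface germ is the fundamental
group of its link. It depends only on the homeomorphism type of the germ.

\begin{theorem}\label{th:normal}
Let $G$ be a group.
\begin{enumerate}
\item\label{it:bounded} There are integers $n$ and $D$ such that every normal
surface germ with local fundamental group $G$ is analytically isomorphic to an
irreducible component of the germ at $0$ of an algebraic subset of $\C^n$
defined by polynomials of degree at most $D$.
\item\label{it:finite} The normal surface germs with local fundamental group
$G$ have only finitely many outer Lipschitz types.
\end{enumerate}
\end{theorem}

Both finiteness theorems are reduced to Mostowski's. A normal surface is a
branched cover of the plane, and we choose the cover so that the resolution
graph controls its discriminant curve. A surface in $\C^3$ is an arc in a space
of plane curves. We show that the topology bounds the contact of this arc with
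the boundary of its equisingularity stratum, and that an arc of bounded contact
can be truncated without changing the Lipschitz type.

The paper has three parts. Part 1 (Section \ref{sec:degree}) collects what we
need about algebraic germs. Part 2 (Sections \ref{sec:projection} and
\ref{sec:covers}) proves Theorem \ref{th:normal}. Part 3 (Sections
\ref{sec:polar} to \ref{sec:example}) proves Theorems \ref{th:hypersurface} and
\ref{th:example}.

\section*{\bf Part 1: Germs of bounded degree}

\section{Degree and approximation}\label{sec:degree}

\begin{definition}[\bf Degree]
An analytic germ in $(\C^n,0)$ has \emph{degree at most $D$} if it is a union of
irreducible components of the germ at $0$ of an algebraic set defined by
polynomials of degree at most $D$. A power series $\varphi(x_1,\dots,x_n)$ is
\emph{algebraic of degree at most $D$} if $P(x,\varphi(x))=0$ for some nonzero
polynomial $P$ of total degree at most $D$.
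\end{definition}

\begin{theorem}[Mostowski]\label{th:mostowski}
For given $n$ and $D$, the germs in $(\C^n,0)$ of degree at most $D$ have
finitely many ambient Lipschitz types.
\end{theorem}

For germs of algebraic sets this is proved in \cite{Mo} (see also \cite{Va}).
It extends to unions of components because a homeomorphism of complex analytic
germs takes irreducible components to irreducible components
\cite[Appendix]{GL}.

Algebraic series are convergent. Sums, products and quotients of algebraic
series of bounded degree have bounded degree. Moreover:
\begin{equation}\label{eq:divides}
\parbox{0.8\textwidth}{a nonzero algebraic series of degree at most $D$ divides
a nonzero polynomial of degree at most $D$.}
\end{equation}
Indeed, if $P$ is chosen irreducible then $P(x,0)$ is such a polynomial.

We also need a uniform version of Artin's approximation theorem \cite{Ar}. The
statement and the method are those of Becker, Denef, Lipshitz and van den Dries
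\cite{BDLD}; we include the short proof.

\begin{lemma}\label{le:artin}
Given $m$ and $N$ there is a $D$ with the following property. Let
$\Phi(x,y,T_1,\dots,T_m)=0$ be a system of at most $m$ polynomial equations of
degree at most $m$. Then every solution $T\in\C[[x,y]]^m$ is congruent modulo
$(x,y)^N$ to a solution whose entries are algebraic of degree at most $D$.
\end{lemma}

\begin{proof}
Otherwise take a counterexample $(\Phi^{(j)},T^{(j)})$ to $D=j$ for each $j$.
Let $K$ be an ultrapower of $\C$ for a nonprincipal ultrafilter on the indices.
Taking classes coefficient by coefficient gives a system $\Phi$ over $K$ with a
solution $T\in K[[x,y]]^m$. By \cite{Ar} there is a solution $T'\equiv T$ modulo
$(x,y)^N$ in the henselization of $K[x,y]$ at the origin. Its entries lie in a
ring $(K[x,y,\eta]/(H))_{(x,y,\eta)}$ with $H(0)=0$ and
$\partial_\eta H(0)\ne0$, so $T'_i=R_i/Q$ for polynomials $R_i,Q$ with
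$Q(0)\ne0$.

The equations $\Phi(T')=0$ amount to polynomial identities
$S\,Q^m\,\Phi(x,y,R/Q)=HM$ with $S(0)\ne0$. These identities, the conditions at
$0$ and the congruence involve finitely many coefficients, so they hold over
$\C$ for almost all $j$. This gives algebraic solutions congruent to $T^{(j)}$
whose degree is bounded independently of $j$, a contradiction.
\end{proof}

\section*{\bf Part 2: Normal surfaces}

\section{A plane projection with bounded discriminant}\label{sec:projection}

Let $(X,0)$ be a normal surface germ and let
$\pi\colon(\widetilde X,E)\to(X,0)$ be a good resolution, so that
$E=\bigcup E_v$ is a nonempty divisor with simple normal crossings. Let $\Gamma$
be its dual graph, weighted by genera and self-intersections, and let
$K_{\widetilde X}$ be the canonical class. The graph is recovered from the
topology by the following theorem.

\begin{theorem}[Neumann \cite{Ne}]\label{th:neumann}
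The local fundamental group of a normal surface singularity determines the
graph of its minimal good resolution, unless this graph is a chain or a cycle
of rational curves. In those cases it leaves finitely many possibilities.
\end{theorem}

The intersection form is negative definite and $K_{\widetilde X}\cdot E_v\ge-1$.
So we can choose an integral cycle $Z=\sum m_vE_v$, depending only on $\Gamma$,
such that
\begin{equation}\label{eq:Z}
-Z\cdot E_v\ge K_{\widetilde X}\cdot E_v+6\quad\text{for all }v,
\end{equation}
and then all $m_v$ are positive. Put $\Lc=\Oc_{\widetilde X}(-Z)$. Since $X$ is
normal, sections of $\Lc$ are functions in the maximal ideal of $\Oc_{X,0}$.
Such cycles were used to produce functions in \cite{CNP} and to bound the
multiplicity in \cite{BFNP}. We use them to control a discriminant.

\begin{lemma}\label{le:jets}
Let $p\ne q$ be points of $E$. The sections of $\Lc$ surject onto
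$\Lc/\m_p^3\Lc$ and onto $\Lc/\m_p^2\m_q^2\Lc$.
\end{lemma}

\begin{proof}
Write either ideal as $\mathcal I=\prod\m_{p_i}^{k_i}$, so that
$\sum(k_i+1)\le6$. Let $\sigma$ blow up the $p_i$, with exceptional curves
$F_i$. The difference between $\sigma^*\Lc-\sum k_iF_i$ and the canonical class
is $\sigma^*(\Lc-K_{\widetilde X})-\sum(k_i+1)F_i$. By \eqref{eq:Z} it has
nonnegative degree on every compact curve. The vanishing theorem of Laufer and
Grauert--Riemenschneider \cite[Theorem 3.2]{La} then gives
$H^1(\widetilde X,\mathcal I\Lc)=H^1(\sigma^*\Lc-\sum k_iF_i)=0$.
\end{proof}

\begin{proposition}\label{prop:projection}
There is a finite map $\ell\colon(X,0)\to(\C^2,0)$ such that the degree of
$\ell$ and the Milnor number of its reduced discriminant curve $\Delta$ are
bounded in terms of $\Gamma$.
\end{proposition}

\begin{proof}
Let $g,h$ be general sections of $\Lc$ and put $\varphi=h/g$. Call a point of
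$E$ \emph{special} if it is a double point of $E$ or a critical point of some
$\varphi|_{E_v}$. We claim:
\begin{enumerate}
\item\label{it:a} as sections of $\Lc$, $g$ and $h$ have no common zero on $E$;
\item\label{it:b} at a critical point of $\varphi|_{E_v}$, the second derivative
of $\varphi|_{E_v}$ and the differential of $\varphi$ on $\widetilde X$ are both
nonzero;
\item\label{it:c} no $\varphi|_{E_v}$ is critical at a double point of $E$;
\item\label{it:d} $\varphi$ takes distinct values at the special points.
\end{enumerate}
These conditions depend only on the images of $g$ and $h$ in the finite
dimensional space $H^0(3E,\Lc)$, and Lemma \ref{le:jets} lets us count
dimensions. Failure of \eqref{it:a} or \eqref{it:b} at a given point has
codimension $2$, while the point has one parameter. Failure of \eqref{it:c} has
codimension $1$. Failure of \eqref{it:d} at a given pair of points, $j$ of which
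are smooth on $E$, has codimension $j+1$, while the pair has $j$ parameters.
This proves the claim.

By \eqref{it:a}, $\ell=(g,h)$ is finite of degree $-Z^2$ and $\varphi$ is a
morphism to $\mathbb P^1$ near $E$. Let $C\subset\widetilde X$ be the strict
transform of the critical curve of $\ell$, and let $p\in E$. After a linear
change of $(g,h)$ we may assume that $g$ generates $\Lc$ at $p$ and that
$\varphi(p)=0$. Note that $dg\wedge dh=g\,dg\wedge d\varphi$.

If $E$ is smooth at $p$, choose coordinates $(s,t)$ with $g=s^m$. Then $C$ has
equation $\varphi_t=0$, so it passes through $p$ only if $p$ is special. In that
case \eqref{it:b} shows that $C$ is smooth and transverse to $E$, and that
$\varphi$ is a coordinate on $C$.

If $p$ is a double point, choose coordinates with $g=s^mt^{m'}$. Then $C$ has
equation $mt\varphi_t-m's\varphi_s=0$. By \eqref{it:c} it is smooth, with
tangent vector $(m\varphi_t,m'\varphi_s)$ at $p$. The value of $d\varphi$ on
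this vector is $(m+m')\varphi_s\varphi_t\ne0$, so $\varphi$ is again a
coordinate on $C$.

Thus each special point gives one branch of $\Delta$, parametrized by
$\varphi\mapsto(g,\varphi g)$. It has multiplicity $m$ or $m+m'$, and it becomes
smooth when the origin of $\C^2$ is blown up. By \eqref{it:d} the branches have
distinct tangents. So one blow-up makes $\Delta$ smooth, and if $k$ is its
multiplicity then its delta invariant is $k(k-1)/2$. Hence
$\mu(\Delta)\le k(k-1)$. Finally $k$ is bounded in terms of $\Gamma$, since by
the Hurwitz formula $\varphi|_{E_v}$ has
$2\operatorname{genus}(E_v)-2-2Z\cdot E_v$ critical points.
\end{proof}

\section{Approximation of branched covers}\label{sec:covers}

\begin{proposition}\label{prop:covers}
Given $d$ and $\mu$ there is a $D$ with the following property. If a normal
surface germ $(X,0)$ has a finite map of degree $d$ to $(\C^2,0)$ whose reduced
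discriminant curve has Milnor number $\mu$, then $(X,0)$ is isomorphic to a germ
of degree at most $D$ in $\C^{d+1}$.
\end{proposition}

\begin{proof}
We approximate the multiplication table of $\Oc_{X,0}$ and show that this does
not change the cover.

By finite determinacy we can choose coordinates in which the discriminant curve
$\Delta$ has a reduced local equation $\delta(x,y)$ which is a polynomial of
degree at most $\mu+1$, and in which the $y$-axis is not tangent to $\Delta$.
Let $k\le\mu+1$ be the multiplicity of $\Delta$ and let $y_1(x),\dots,y_k(x)$ be
its Puiseux roots. We have $\sum_{i\ne j}\ord(y_i-y_j)=\mu+k-1$. Put
$$M=\mu+k+1,\qquad \kappa=dkM,\qquad N=2\kappa .$$
In particular $\ord(y_i-y_j)<M$ for $i\ne j$.

The ring $\Oc_{X,0}$ is Cohen--Macaulay, so it is free over $R=\C\{x,y\}$.
Choose a basis $e_1=1,e_2,\dots,e_d$ with $e_2,\dots,e_d$ vanishing at $0$, and
write $e_ie_j=\sum_lc_{ij}^le_l$. The discriminant
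$\disc=\det(\operatorname{Tr}(e_ie_j))$ is a universal polynomial in the
$c_{ij}^l$. It vanishes only on $\Delta$, and to order less than $d$ on each
branch because $X$ is normal. So
\begin{equation}\label{eq:disc}
\disc\,T=\delta^d\quad\text{for some }T\in R.
\end{equation}
Consider the system in the unknowns $c_{ij}^l$ and $T$ formed by \eqref{eq:disc}
and the equations saying that the multiplication is commutative and associative
with unit $e_1$. By Lemma \ref{le:artin} it has an algebraic solution, of degree
bounded in terms of $d$ and $\mu$, congruent to ours modulo $(x,y)^N$.

This solution defines an $R$-algebra $A'$, free of rank $d$. It is local, since
it agrees with $\Oc_{X,0}$ modulo $(x,y)$. Its discriminant $\disc'$ divides
$\delta^d$, so it is reduced and unramified outside $\Delta$. It is therefore
the local ring of a reduced surface germ $X'\subset\C^{d+1}$ with coordinates
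$x,y,e_2,\dots,e_d$. By \eqref{eq:divides} the characteristic polynomial of
$e_i$ divides a nonzero polynomial $P_i(x,y,e_i)$ of bounded degree. The set
$\{P_2=\dots=P_d=0\}$ contains $X'$ and is finite over a general point of
$\C^2$. Each component of $X'$ covers a neighbourhood of $0$ in $\C^2$, so it is
a component of the germ of this set. Hence $X'$ has bounded degree.

It remains to show that $X'\cong X$. Choose $C$ with $|y_i(x)|\le C|x|$. For
small $r$ put
$$B=\{|x|\le r,\ |y|\le(C+1)r\},$$
$$\Omega=\{(x,y)\in B:\ |x|=r,\ |y-y_i(x)|\ge r^M\text{ for all }i\}.$$
The discs removed from each fiber are disjoint. So the inclusion of $\Omega$ in
$B\setminus(\Delta\cup\{x=0\})$ is a homotopy equivalence, and
$\pi_1(\Omega)\to\pi_1(B\setminus\Delta)$ is surjective. On $\Omega$ both
$|\disc|$ and $|\disc'|$ are at least a constant times $r^\kappa$. Here and
below constants are independent of $r$.

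Fix a point of $\Omega$, and view the points of $X$ and $X'$ above it as linear
forms on the vector space with basis $e_1,\dots,e_d$. Let $p_1,\dots,p_d$ be the
points of $X$. The matrix $(p_j(e_i))$ is bounded and the square of its
determinant is $\disc$. So distinct $p_j$ are at distance at least a constant
times $r^{\kappa/2}$, and the same holds for the points of $X'$. Also the basis
$\epsilon_1,\dots,\epsilon_d$ dual to the $p_j$ has size $O(r^{-\kappa/2})$. It
consists of orthogonal idempotents for the multiplication of $X$.

Let $p'$ be a point of $X'$ in the same fiber, and put $t_j=p'(\epsilon_j)$. The
two multiplications differ by $O(r^N)$, so
$$t_j^2=t_j+O(r^{\kappa}),\qquad\textstyle\sum_jt_j=1 .$$
Hence one $t_j$ is $1+O(r^\kappa)$ and the others are $O(r^\kappa)$. Since
$p'=\sum t_jp_j$, the point $p'$ is within $O(r^\kappa)$ of one $p_j$. This is
much less than the distances within either fiber. So sending $p'$ to the nearest
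$p_j$ is an isomorphism between the two coverings of $\Omega$.

By the surjectivity on fundamental groups, the coverings are isomorphic over
$B\setminus\Delta$. Thus $X$ is the normalization of $X'$, and we get an
inclusion of $R$-algebras $A'\subset\Oc_{X,0}$. If $J$ is its determinant then
$\disc'=J^2\disc$. But $\disc'\equiv\disc$ modulo $(x,y)^N$ and
$\ord\disc\le dk<N$. So $J$ is a unit and $A'=\Oc_{X,0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:normal}]
We may ignore the smooth germ. By Theorem \ref{th:neumann} only finitely many
minimal graphs occur for a given group. Propositions \ref{prop:projection} and
\ref{prop:covers} give \eqref{it:bounded}, and Theorem \ref{th:mostowski} then
gives \eqref{it:finite}.
\end{proof}

\section*{\bf Part 3: Hypersurfaces}

\section{Polar invariants from topology}\label{sec:polar}

Let $X=\{f=0\}\subset(\C^3,0)$ with $f$ reduced and of order at least $2$.
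Choose coordinates $(x,y,z)$ with $x$ a generic linear form. The plane curve
$X\cap\{x=0\}$ is reduced; let $\mu'$ be its Milnor number. The $1$-cycle
$\{f_y=f_z=0\}$ decomposes as $\Pi+\sum\mu_i\Sigma_i$. Here the $\Sigma_i$ are
the branches of the singular locus $\Sigma$ of $X$, the $\mu_i$ are the
transversal Milnor numbers, and the relative polar curve $\Pi$ has no component
in $X$. Put
$$\tau=(\Pi\cdot\{f=0\})_0 .$$
So $\tau$ is the order in $t$ of the product of the nonzero critical values of
$f|_{\{x=t\}}$ near the origin, counted with multiplicity. The aim of this
section is to prove:

\begin{proposition}\label{prop:bounds}
The numbers $\mu'$ and $\tau$ are bounded in terms of the embedded topological
type of $X$.
\end{proposition}

We need a lemma about curves on normal surfaces.

\begin{lemma}\label{le:curve}
Let $C$ be a curve germ on a normal surface germ $(Y,0)$. The multiplicities of
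the branches of $C$ are bounded in terms of the homeomorphism type of the germ
of the pair $(Y,C)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph of the minimal good resolution of the pair, with an
arrow for each branch $C_i$. If $\Gamma$ is empty the branches are smooth. The
same holds if $\Gamma$ together with its arrows is a chain of rational curves,
since then $Y$ is a cyclic quotient and its maximal ideal defines the reduced
exceptional divisor. Leave these cases aside.

By Lemma \ref{le:jets} the sheaf $\Lc$ is generated by its sections. So a branch
whose arrow is at the vertex $v$ has multiplicity at most $m_v$. It therefore
suffices to show that the oriented homeomorphism type of the pair determines
$\Gamma$.

Replace the arrow of $C_i$ by a rational vertex of weight $-n_i$, with all $n_i$
large. The result $\Gamma(n)$ is negative definite, so it is the minimal good
resolution graph of a normal singularity. It is neither a chain nor a cycle of
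rational curves. Its local fundamental group is the quotient of the local
fundamental group of $Y\setminus C$ by the relations $b_i=a_i^{n_i}$, where
$a_i$ is the meridian of $C_i$ and $b_i$ is a longitude.

An orientation preserving homeomorphism $(Y,C)\to(Y',C')$ induces an isomorphism
of the groups of the complements. Up to conjugation it takes $(a_i,b_i)$ to
$(a_i',b_i'a_i'^{\,s_i})$ for some integer $s_i$, or to the pair of their
inverses. So $\Gamma(n)$ and $\Gamma'(n-s)$ have isomorphic groups, and they are
isomorphic by Theorem \ref{th:neumann}. For large $n_i$ the new vertices are
recognized by their weights. Hence $\Gamma\cong\Gamma'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounds}]
An embedded topological type splits into finitely many classes for
homeomorphisms which preserve the orientations of $\C^3$ and of each component
of $X$. We work in one such class. These homeomorphisms preserve the homology of
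the Milnor fiber and its monodromy at each point of $X$ (L\^e \cite{Le1}). So
they preserve the Euler characteristic $\chi$ of the Milnor fiber at $0$. They
also preserve $\Sigma$ and the $\mu_i$, since the Milnor fiber at a point of
$\Sigma_i\setminus\{0\}$ has Euler characteristic $1-\mu_i$.

We first bound the multiplicity of $X$. The monodromy eigenvalues at points near
$0$ form a finite set of roots of unity, which depends only on the class. Let
$q$ be a common multiple of their orders. Let $\theta>0$ be the log canonical
threshold of $f$ at $0$. Then $-\theta$ is a root of the local Bernstein--Sato
polynomial \cite[Theorem 10.6]{Ko}, so $e^{-2\pi i\theta}$ is one of these
eigenvalues \cite{Ma}. Hence $\theta\ge1/q$. Blowing up the origin gives
$\theta\le3/\mult X$, so $\mult X\le3q$.

Next we bound the multiplicities of the $\Sigma_i$. The points of the
normalization of $X$ are the local irreducible components of $X$, so
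homeomorphisms lift to normalizations. Let $\gamma$ be a branch lying over
$\Sigma_i$ in a component $Y$ of the normalization. Its multiplicity is bounded
by Lemma \ref{le:curve}. Two generic linear forms give a finite map $Y\to\C^2$
of degree $d\le\mult X$. Every $h$ in the maximal ideal of $Y$ satisfies a monic
equation of degree $d$ whose other coefficients lie in the ideal of these two
forms. So $d\cdot\ord_\gamma h\ge\ord_\gamma(x,y,z)$, and
$$\mult\Sigma_i\le\ord_\gamma(x,y,z)\le d\cdot\mult\gamma .$$
Thus $k=\sum\mu_i\mult\Sigma_i$ is bounded.

Finally let $\nu=(\Pi\cdot\{x=0\})_0$, so that $\mu'=\nu+k$. For generic $x$ the
curve $\Pi$ is transverse to $\{x=0\}$ \cite[IV.5]{Te}. Since $f$ has order at
least $2$, this gives $\tau\ge2\nu$. The Milnor fiber of $f$ is obtained from
that of $f|_{\{x=0\}}$ by attaching $\tau$ cells of dimension $2$ \cite{Le2}.
Hence $\chi=1-\mu'+\tau$, and
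$$\nu\le\tau-\nu=\chi-1+k .$$
This bounds $\nu$, and therefore $\tau$ and $\mu'$.
\end{proof}

\section{Lipschitz vector fields on families of plane curves}\label{sec:fields}

Fix an integer $e\ge2$. Let $A$ be the affine space of polynomials
$$F(y,z;a)=y^e+z^e+\sum_{i+j<e}a_{ij}y^iz^j .$$
The algebra $\C[A][y,z]/(F_y,F_z)$ is free of rank $(e-1)^2$ over $\C[A]$. In
particular all the curves $\{F(\,\cdot\,;a)=0\}$ are reduced. The characteristic
polynomial of multiplication by $F$ on this algebra is
$$\sum_jc_j(a)T^j=\prod_p\bigl(T-F(p;a)\bigr)^{\mu_p},$$
where $p$ runs over the critical points of $F(\,\cdot\,;a)$ and $\mu_p$ is the
Milnor number. Put
$$V_k=\{a\in A:\ c_0(a)=\dots=c_{k-1}(a)=0\}.$$
For $a\in V_k$, the sum of the Milnor numbers of the curve
$\{F(\,\cdot\,;a)=0\}$ equals $k$ if and only if $c_k(a)\ne0$.

\begin{definition}[\bf Charts]
A \emph{chart} of $V_k$ is a smooth affine variety $U$ with a morphism
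$\pi\colon U\to V_k$ and an \'etale morphism $b=(b_1,\dots,b_r)\colon U\to\C^r$.
\end{definition}

There is a finite set of charts such that every holomorphic arc
$(\C,0)\to V_k$ lifts to one of them. To see this, resolve $V_k$, then resolve
the closed subset over which that resolution is not an isomorphism, and so on.
Every arc lifts to one of these smooth varieties by properness, and each of them
is covered by finitely many affine open sets with \'etale coordinates.

Fix a chart. We write $F$ also for its pullback to $\C^2\times U$, and we put
$c=c_k\circ\pi$ and $\Xc=\{F=0\}\subset\C^2\times U$. The next proposition says
that the coordinate vector fields of $U$ have Lipschitz lifts to $\Xc$ once they
are multiplied by a fixed power of $c$.

\begin{proposition}\label{prop:fields}
There are an integer $L\ge1$ and locally Lipschitz functions
$p_i,q_i\colon\Xc\to\C$, for $i=1,\dots,r$, such that on $\Xc$
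\begin{equation}\label{eq:field}
c^L\,\frac{\partial F}{\partial b_i}+p_iF_y+q_iF_z=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\widetilde\Oc$ be the sheaf of meromorphic functions on $\Xc$ which are
locally Lipschitz for the outer metric. We recall its description by Pham and
Teissier \cite{PT}. Let $\overline\Xc$ be the normalization, and let $W$ be the
exceptional divisor, as a scheme, of the normalized blow-up of
$\overline\Xc\times\overline\Xc$ along $\overline\Xc\times_\Xc\overline\Xc$. A
holomorphic function $h$ on $\overline\Xc$ is in $\widetilde\Oc$ if and only if
$h\otimes1-1\otimes h$ restricts to zero on $W$. So $\widetilde\Oc$ is the
kernel of an $\Oc_\Xc$-linear map between the direct images of
$\Oc_{\overline\Xc}$ and $\Oc_W$ under proper algebraic morphisms. It is
therefore the analytification of a coherent algebraic sheaf.

The same is then true of
$\mathcal Q=\widetilde\Oc/(F_y\widetilde\Oc+F_z\widetilde\Oc)$. We will show
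that the section $\partial F/\partial b_i$ of $\mathcal Q$ is zero wherever
$c\ne0$. It is then killed by a power of $c$, and since $\Xc$ is affine this
gives \eqref{eq:field}.

So let $(p,u_0)\in\Xc$ with $c(u_0)\ne0$. If the curve over $u_0$ is smooth at
$p$ then $F_y$ or $F_z$ is a unit and there is nothing to prove. Suppose it is
singular at $p$, with Milnor number $\mu$ and multiplicity $m$.

For $u$ near $u_0$ the curve over $u$ still has total Milnor number $k$. Its
singular points lie near those of the curve over $u_0$, where the critical
points of $F$ have total multiplicity exactly $k$. Hence all the critical points
near $p$ lie on the curve. By the non-splitting theorem of Gabrielov, Lazzeri
and L\^e \cite{Le3}, they form a single point $p(u)$, with Milnor number $\mu$.
Its coordinates are holomorphic in $u$, since they are traces divided by $\mu$.
Translating $p(u)$ to the origin changes $\partial F/\partial b_i$ by a
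holomorphic combination of $F_y$ and $F_z$, so we may assume $p(u)=0$.

We now have a $\mu$-constant family of plane curve germs, which is equimultiple
\cite{LR}. After a linear change of $(y,z)$ it is given by a Weierstrass
polynomial of degree $m$ in $z$. Its discriminant has order $\mu+m-1$ in $y$ for
every $u$, so it is a unit times a power of $y$. Setting $y=w^{m!}$, the roots
$z_j(w,u)$ are therefore holomorphic, and each difference $z_j-z_l$ is a unit
times a power of $w$. By equimultiplicity each $z_j$ is divisible by $y$.

The meromorphic function $h=-(\partial F/\partial b_i)/F_z$ equals
$h_j=\partial z_j/\partial b_i$ on the sheet $z=z_j$. It follows from the above
that $z_j$ and $h_j$ have bounded first derivatives with respect to $(y,u)$ on
$\{y\ne0\}$, and that
\begin{equation}\label{eq:vertical}
|h_j-h_l|\le C|z_j-z_l| .
\end{equation}
To see that $h$ is Lipschitz we use a lifted path followed by a vertical
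segment, as in \cite{NP}. Let $P,Q$ be points of $\Xc\setminus\{y=0\}$ near
$(0,u_0)$. Join their images in $(y,u)$-space by a path of length $O(|P-Q|)$
which avoids $\{y=0\}$, and lift it starting at $P$. The end point $P'$ has
$|P-P'|=O(|P-Q|)$ and $|h(P)-h(P')|=O(|P-Q|)$. The points $P'$ and $Q$ have the
same image, so \eqref{eq:vertical} gives
$|h(P')-h(Q)|\le C|P'-Q|=O(|P-Q|)$. Thus $h\in\widetilde\Oc$, and
$\partial F/\partial b_i\in F_z\widetilde\Oc$ as required.
\end{proof}

\section{Proof of finiteness for surfaces in $\C^3$}\label{sec:proof}

Theorem \ref{th:hypersurface} follows from Proposition \ref{prop:bounds},
Theorem \ref{th:mostowski} and the following result.

\begin{proposition}\label{prop:truncation}
Given $B$ there is a $D$ such that every reduced singular surface germ in
$(\C^3,0)$ with $\mu'\le B$ and $\tau\le B$ has the ambient Lipschitz type of a
germ of degree at most $D$.
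\end{proposition}

\begin{proof}
Take $e=B+3$ in Section \ref{sec:fields}. For each $k\le B$ fix a finite set of
charts of $V_k$ to which all arcs lift. Choose one exponent $L$ for which
Proposition \ref{prop:fields} holds in all these charts, and put $N=LB+1$. These
choices depend only on $B$.

\subsection*{The surface as an arc}
Let $X=\{f=0\}$ be as in the statement. The germ $f(0,y,z)$ is
$(B+1)$-determined. So it is right equivalent to the germ at $0$ of the
polynomial $F(\,\cdot\,;a_0)$ obtained by adding to its $(B+1)$-jet a general
form of degree $B+2$ and $y^e+z^e$. By Bertini's theorem the curve
$\{F(\,\cdot\,;a_0)=0\}$ is smooth away from $0$.

The monomials of degree less than $e$ span the local Milnor algebra, so $F$ is a
versal unfolding of this germ for right equivalence. Hence, after an analytic
change of coordinates which preserves $x$,
$$f(x,y,z)=F(y,z;\alpha(x))$$
for a holomorphic arc $\alpha$ in $A$ with $\alpha(0)=a_0$. This change does not
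affect $\tau$.

Among the critical values of $F(\,\cdot\,;\alpha(x))$, some number $k\le B$
vanish identically. The remaining ones which come from critical points near $0$
have a product of order $\tau$ in $x$. The others are nonzero at $x=0$. So
$\alpha$ lies in $V_k$ and $\ord c_k(\alpha(x))=\tau$. Lift $\alpha$ to an arc
$u(x)$ in one of our charts $U$.

\subsection*{Truncation}
Write $b(u(x))=P(x)+x^N\beta(x)$, where $P$ is a polynomial map of degree less
than $N$. For $s\in\C$ with $|s|<2$, let $u_s(x)$ be the arc in $U$ defined by
$$u_s(0)=u(0),\qquad b(u_s(x))=P(x)+sx^N\beta(x).$$
Put $G(x,y,z,s)=F(y,z;\pi(u_s(x)))$ and let $X_s\subset(\C^3,0)$ be the zero set
of $G$ for fixed $s$. Thus $X_1=X$.

The graph of $u_0$ lies in the algebraic curve $\{(x,u):b(u)=P(x)\}$, whose
degree is bounded in terms of $U$ and $N$ by B\'ezout's theorem. So the
coordinates of $u_0$ are algebraic series of bounded degree, and so is
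$G(x,y,z,0)$. By \eqref{eq:divides} the germ $X_0$ has bounded degree. It
remains to show that $X_0$ and $X_1$ have the same ambient Lipschitz type.

\subsection*{Trivialization}
Since $u_s\equiv u$ modulo $x^N$ and $N>\tau$, the function $c(u_s(x))$ is
$x^\tau$ times a unit. Since $N>L\tau$, the functions
$$\rho_i(x,s)=\frac{x^N\beta_i(x)}{c(u_s(x))^L}$$
are holomorphic and vanish for $x=0$. Extend the functions $p_i,q_i$ of
Proposition \ref{prop:fields} to Lipschitz functions on a neighbourhood of
$(0,0,u(0))$ in $\C^2\times U$, and evaluate them at $(y,z,u_s(x))$. Then
$$v=\frac\partial{\partial s}
+\Bigl(\sum_i\rho_ip_i\Bigr)\frac\partial{\partial y}
+\Bigl(\sum_i\rho_iq_i\Bigr)\frac\partial{\partial z}$$
is a Lipschitz vector field near $\{0\}\times[0,1]$ in $\C^3\times\C$. It equals
$\partial/\partial s$ on $\{x=0\}$. So its flow for real time $1$ gives a germ of
bilipschitz homeomorphism from $(\C^3,0)\times\{0\}$ to $(\C^3,0)\times\{1\}$.

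We have $G_s=\sum_i\rho_i\,c^L\,\partial F/\partial b_i$, so \eqref{eq:field}
gives $v(G)=0$ on $H=\{G=0\}$. The function $G$ is reduced, because it is so for
each fixed $(x,s)$. Hence $v$ is tangent to the regular part of $H$, and a
trajectory which starts there stays in $H$ until it meets the singular locus.
Now $H$ has real dimension $6$ and its singular locus has real dimension at most
$4$. The flow is Lipschitz, so the trajectories which meet the singular locus
sweep out a set of Hausdorff dimension at most $5$. The other points of $H$ are
dense in $H$, so by continuity the flow preserves $H$ in both directions. It
therefore takes $X_0$ onto $X_1$.
\end{proof}

\section{Hypersurfaces of higher dimension}\label{sec:example}

The proof of Proposition \ref{prop:fields} depends on the Lipschitz triviality
of $\mu$-constant families of plane curves. This fails for families of surfaces,
and the exponent $k$ in Theorem \ref{th:example} measures the speed at which
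such a family degenerates.

\begin{proof}[Proof of Theorem \ref{th:example}]
The polynomial $F_t=x^3z+tx^2y^2+y^5+z^{10}$ is weighted homogeneous for the
weights $(3,2,1)$. It has an isolated singularity for $t=0$, and hence for small
$t$. Trivialize the smooth family of its links in $S^5$ over a small disc, and
extend using the weighted action of $\R_{>0}$. This trivializes the family
$(\C^3,\{F_t=0\})$ topologically. Substituting $t=w^k$ shows that every $X_k$
has the embedded topological type of $\{F_0=0\}\times\C^{n-3}$.

The singular locus of $X_k$ is $S=\{x=y=z=0\}$. At a point of $S$ the tangent
cone is
$$(\{x=0\}\cup Q_t)\times\C^{n-3},\qquad Q_t=\{xz+ty^2=0\},\quad t=w^k .$$
For $t\ne0$ the component $Q_t\times\C^{n-3}$ fails to be a topological manifold
exactly along $S$, since $Q_t$ is a cone over $\R\mathbb P^3$. At all other
points of $X_k$, including those of $S$ with $w=0$, the components of the
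tangent cone are hyperplanes.

For $0<|t|\le1$ let $\sigma(t)$ be the infimum of
$\operatorname{diam}(\gamma)/\operatorname{dist}(\gamma,S)$ over all
non-contractible loops $\gamma$ in $(Q_t\setminus\{0\})\times\C^{n-3}$. We have
$\sigma(1)>0$ because $Q_1$ is a cone over a compact manifold. We claim that
\begin{equation}\label{eq:systole}
\sigma(1)\,|t|^{1/2}\le\sigma(t)\le4\,|t|^{1/2}.
\end{equation}
The first inequality comes from the linear map $y\mapsto\sqrt t\,y$, which takes
$Q_t$ to $Q_1$. The second comes from the loop
$(\sqrt t\,e^{i\vartheta},1,-\sqrt t\,e^{-i\vartheta})$. This loop is not
contractible, since its lifts by the double cover
$(a,b)\mapsto(a^2,ab/\sqrt t,-b^2)$ are not closed.

Now let $\Phi\colon(X_k,0)\to(X_l,0)$ be $K$-bilipschitz for the outer metrics.
Rescaling and passing to a limit, as in \cite{Sa}, gives a $K$-bilipschitz
homeomorphism between the tangent cones at $p$ and $\Phi(p)$, for each $p$. It
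takes components to components. So $\Phi$ preserves $S\setminus\{w=0\}$, and
hence also $S$ and $S\cap\{w=0\}$. For $p\in S\setminus\{w=0\}$, the
$w$-coordinates $w$ of $p$ and $w'$ of $\Phi(p)$ therefore have comparable
absolute values. Moreover $\sigma(w^k)$ and $\sigma(w'^{\,l})$ differ by a factor
of at most $K^2$. By \eqref{eq:systole}, $|w|^{k/2}$ and $|w|^{l/2}$ are
comparable as $w\to0$. Thus $k=l$.
\end{proof}

\end{document}
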